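\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\abs}[1]{\left|#1\right|}
\title[The closing lemma for Reeb pseudo-rotations]{Spectral rigidity and the strong closing lemma for Reeb pseudo-rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Irie's strong closing property for every non-degenerate, dynamically convex Reeb flow on the standard sphere $S^{2n-1}$ with finitely many prime closed orbits. The period of the new orbit is bounded polynomially in terms of the size of the perturbation. The proof uses Cant's persistence module of Floer groups of contactomorphisms. We show that whenever the closed orbits nearly close up together, the Reeb flow carries a Floer class which is invertible up to a small shift. It follows as well that the flow is $C^{0}$-rigid if its periods are exponentially Liouville, and that the barcode of every contact isotopy is almost periodic.
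\end{abstract}

\maketitle

\section{Introduction}

Let $W\subset\C^{n}$, $n\ge2$, be a star-shaped domain with smooth boundary $Y$, contact form $\alpha$, and Reeb flow $R_{s}$. This paper is about the smooth closing problem for $R_{s}$: can a closed orbit be created in a prescribed open set by a $C^{\infty}$-small perturbation?

In dimension three the answer is always positive, by Irie \cite{Iri15}. In higher dimensions Irie formulated the \emph{strong closing property} \cite{Iri22}. Chaidez, Datta, Prasad and Tanny proved it for ellipsoids \cite{CDPT}. \c{C}ineli and Seyfaddini \cite{CS} and Chaidez and Tanny \cite{CT} extended it to flows which are very well approximated by periodic ones, a class containing examples of Anosov--Katok type.

For Hamiltonian diffeomorphisms of $\C P^{n}$ no approximation hypothesis is needed. Ginzburg and G\"urel showed that the iterates of every pseudo-rotation return to the identity in the spectral norm \cite{GG}, and the closing lemma for these maps is proved in \cite{CS}. Reeb pseudo-rotations have been studied closely by \c{C}ineli, Ginzburg and G\"urel \cite{CGG24,CGG26a,CGG26b}, but to our knowledge the Reeb counterparts of both statements have remained open when $n\ge3$. The Hamiltonian proof relies on the unit of quantum cohomology, which gives every map a non-trivial spectral invariant. It has no direct translation, because the symplectic cohomology of $\C^{n}$ vanishes.

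We prove both statements for non-degenerate dynamically convex flows. The framework is that of Cant \cite{Can23}, developed independently in \cite{DUZ} and based on the groups of \cite{MU}. It attaches to every contact isotopy a persistence module, whose parameter is the Reeb time and runs over the whole real line. Two of its features are decisive here. Negative times provide room for inverses, and arbitrary contact isotopies can be used to test a class near any point of $Y$.

\subsection{Definition of terms and statement of results}

\subsubsection{Pseudo-rotations}
The form $\alpha$ is \emph{dynamically convex} if every closed orbit has Conley--Zehnder index $\mu\ge n+1$. This holds when $Y$ is positively curved \cite{HWZ}. Throughout the paper, \emph{pseudo-rotation} means a non-degenerate, dynamically convex Reeb flow on $Y$ with finitely many prime closed orbits. These need not be integrable, and can be ergodic \cite{Kat}.

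Denote the prime orbits by $x_{1},\dots,x_{m}$ and their periods by $a_{1},\dots,a_{m}$. Let $a_{\min},a_{\max}$ be the extreme periods, and put $\Spec=a_{1}\Z\cup\dots\cup a_{m}\Z$.

\subsubsection{The strong closing property}
The form $\alpha$ has this property if, for every smooth $f\ge0$ which is not identically zero, there is $\tau\in[0,1]$ such that $(1+\tau f)\alpha$ has a closed Reeb orbit meeting the support of $f$. Our main result is a quantitative version.

\begin{theorem}\label{thm:closing}
Let $\alpha$ be a pseudo-rotation with $m$ prime orbits, and let $f\ge0$ be smooth and not identically zero. There is a constant $C$ with the following property. For every sufficiently small $\tau_{0}>0$ there is $\tau\in(0,\tau_{0}]$ such that $(1+\tau f)\alpha$ has a closed Reeb orbit which meets $\{f>0\}$ and has period at most $C\tau_{0}^{1-m}$.
\end{theorem}

No arithmetic condition is imposed on the periods, and no periodic flow is assumed to lie near $R_{s}$.

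\subsubsection{Return times}
A number $T$ is a \emph{$\delta$-return time} if there are positive even integers $K_{1},\dots,K_{m}$ such that:
\begin{equation*}
0<T-K_{w}a_{w}<\delta\quad\text{for }w=1,\dots,m.
\end{equation*}
Such times form an unbounded set with bounded gaps, since a linear flow on a torus is minimal on each orbit closure. For small $\delta$ there is one with $T\le C\delta^{1-m}$. Indeed, Dirichlet's theorem gives a positive integer $l\le C\delta^{1-m}$ such that $2la_{1}$ is within $\delta/2$ of an even multiple of each $a_{w}$, and one takes $T=2la_{1}+\delta/2$.

\subsubsection{Spectral rigidity}
Following \cite{Can23}, for a contact isotopy $\varphi_{t}$ of $Y$ set:
\begin{equation*}
V_{s}(\varphi)=\HF(\varphi_{t}^{-1}\circ R_{st}),\qquad V_{s}=V_{s}(\id).
\end{equation*}
The definition is recalled in \S\ref{sec:hf}. There are products $V_{s}\otimes V_{s'}\to V_{s+s'}$, and a unit $1$ which spans $V_{\epsilon}$ for $0<\epsilon<a_{\min}$.

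\begin{theorem}\label{thm:rigid}
Let $\alpha$ be a pseudo-rotation, and take coefficients in $\F_{p}$, where $p>a_{\max}/a_{\min}$ is an odd prime. There is $\delta_{0}>0$ such that, whenever $\delta<\delta_{0}$, $T$ is a $\delta$-return time, and $\epsilon\in[p\delta,2p\delta]$, there are classes:
\begin{equation*}
e\in V_{T}\quad\text{and}\quad e'\in V_{\epsilon-T}\quad\text{with}\quad ee'=e'e=1\in V_{\epsilon}.
\end{equation*}
\end{theorem}

The proof has two steps. A local computation shows that $e$ acts invertibly on certain iterates of a single closed orbit, negative iterates included. This information is then carried along the barcode, one bar at a time, down to the bar of the unit. What makes the second step work is that $e^{p}$ commutes with the BV operator in characteristic $p$.

\subsection{Consequences of spectral rigidity}

\subsubsection{Uniform recurrence and $C^{0}$-rigidity}
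Measure distances in $Y$ by the angle seen from the origin, and write $U_{\rho}(q)$ for the open ball of radius $\rho$ about $q$. Call the periods \emph{exponentially Liouville} if for every $A>0$ there is a $\delta$-return time $T$ with $\delta<e^{-AT}$.

\begin{theorem}\label{thm:c0}
Let $\alpha$ be a pseudo-rotation. There is $C>0$ such that, for small $\delta$ and every $\delta$-return time $T$, every ball of radius $C\delta^{1/4}$ meets its image under $R_{T}$. If the periods are exponentially Liouville, then $R_{T_{i}}\to\id$ uniformly along a sequence $T_{i}\to\infty$. In that case the flow is not topologically mixing.
\end{theorem}

This is the Reeb version of theorems of Bramham \cite{Bra} for the disc and of Ginzburg and G\"urel \cite{GG} for $\C P^{n}$. The passage from small balls to the $C^{0}$-distance is modelled on \cite{JS}.

\subsubsection{Almost periodicity of barcodes}
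The Hofer-type estimate of \cite{Can23} compares the barcode of $\varphi$ with its translate by $T$ at a cost of $T$. For a pseudo-rotation the cost is arbitrarily small.

\begin{prop}\label{prop:periodic}
In the setting of Theorem \ref{thm:rigid}, for every contact isotopy $\varphi_{t}$ the persistence modules $V_{s}(\varphi)$ and $V_{s+T}(\varphi)$ are $\epsilon$-interleaved.
\end{prop}

\begin{proof}
Multiplication by $e$ and $e'$ gives maps $V_{s}(\varphi)\to V_{s+T}(\varphi)$ and $V_{s+T}(\varphi)\to V_{s+\epsilon}(\varphi)$, which commute with the structure maps. Both compositions are multiplication by $1\in V_{\epsilon}$, and this is a structure map.
\end{proof}

\subsection{Further questions}

\subsubsection{Degenerate flows}
We do not treat degenerate flows. The rank one theorem quoted in \S\ref{sec:barcode} holds for them, but Lemma \ref{lem:local} uses non-degeneracy. Does Theorem \ref{thm:closing} hold for every convex hypersurface with finitely many closed characteristics?

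\subsubsection{Dynamical convexity}
This hypothesis enters only through Theorem \ref{thm:cgg}. It is conjectured to be automatic when there are finitely many prime orbits; see \cite{CGG26a}.

\section{Invertible classes and closed orbits}

The standard Floer theory is collected in \S\ref{sec:hf} and \S\ref{sec:windows}, and the input from \cite{CGG24} in \S\ref{sec:barcode}. Theorem \ref{thm:rigid} is proved in \S\ref{sec:proof-rigid}. Theorems \ref{thm:closing} and \ref{thm:c0} are deduced from it in \S\ref{sec:applications}.

Coefficients are in $\F_{p}$, with $p$ as in Theorem \ref{thm:rigid}. Some references for \S\ref{sec:hf} work over $\F_{2}$; we count the same moduli spaces with the usual coherent orientations. A generator of index $\mu$ is given degree $\mu-n$. Thus the unit has degree $0$, products add degrees, and the differential has degree $-1$.

\subsection{Floer groups of contact isotopies}\label{sec:hf}

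Let $r$ be the function on $\C^{n}$ which is homogeneous of degree two and equals $1$ on $Y$. A contact Hamiltonian $h_{t}:Y\to\R$, $t\in[0,1]$, generates an isotopy $\varphi_{t}$. A \emph{discriminant point} of $\varphi_{1}$ is a fixed point $y$ with $(\varphi_{1}^{*}\alpha)_{y}=\alpha_{y}$. We call $h$ \emph{admissible} if $\varphi_{1}$ has no such point.

For admissible $h$, the group $\HF(h)=\HF(\varphi_{t})$ is the Floer group of any Hamiltonian on $\C^{n}$ which equals $rh_{t}$ outside a compact set \cite{MU,Can23}. Periodicity in $t$ is arranged by a fixed reparametrization of time, which preserves inequalities between Hamiltonians. We use the following facts.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $h\le h'$ pointwise, there is a continuation map $\HF(h)\to\HF(h')$, and these maps are functorial. The map is an isomorphism if $h$ and $h'$ are joined by a smooth monotone family of admissible Hamiltonians \cite{UZ}.
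\item\label{H2} There is an associative product $\HF(\varphi_{t})\otimes\HF(\varphi'_{t})\to\HF(\varphi_{t}\varphi'_{t})$, defined when all three isotopies are admissible. It commutes with continuation maps, and multiplication by $1\in V_{\epsilon}$ is a continuation map \cite{Can24}. On the groups $V_{s}$ it is the usual graded commutative product.
\item\label{H3} For fixed $\varphi_{1}$, the set of $s$ for which $R_{s}\varphi_{1}$ has a discriminant point is closed and nowhere dense, by Sard's theorem.
\end{enumerate}

Since $R_{s}$ preserves $\alpha$, the isotopy $R_{st}\varphi_{t}$ is generated by:
\begin{equation}\label{eq:compose}
s+h_{t}\circ R_{-st}.
\end{equation}

\subsection{Action windows}\label{sec:windows}

\subsubsection{Definition}
We regard $x_{w}^{k}$ as a closed orbit of period $ka_{w}$ for every non-zero $k\in\Z$, with $\mu(x_{w}^{-k})=-\mu(x_{w}^{k})$. The prime orbit $x_{w}$ is \emph{alternating} if $\mu(x_{w}^{2})-\mu(x_{w})$ is odd. Even iterates of alternating orbits are \emph{bad}, and all other orbits are \emph{good}. The good iterates of a given prime orbit have indices of the same parity.

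Consider Hamiltonians $H=h(r)$ with $h(1)<0$, where $h$ is:
\begin{enumerate}[label=(\roman*)]
\item constant near $0$ and concave on a short interval $[0,r_{0}]$,
\item strictly convex on a short interval around $1$, and
\item linear elsewhere, with slopes $s_{-}\ll0\ll s_{+}$ outside $\Spec$.
\end{enumerate}
In the convex region, $x_{w}^{k}$ appears where $h'=ka_{w}$, and its action $rh'-h$ is close to $ka_{w}$. The orbits in the concave region have action close to $s_{-}$.

For an interval $I$ with endpoints outside $\Spec$, let $V_{I}$ be the direct limit over such $H$ of the Floer groups in the action window $I$. For bounded $I$ these are the filtered Rabinowitz Floer groups \cite{CFO,CO}. The limit is attained once $\abs{s_{\pm}}$ are large, and $\abs{h(1)}$ and the two intervals are small.

One has $V_{(-\infty,s)}=V_{s}$. Indeed, the generators of action below $s$ are those of the Hamiltonian obtained by continuing $h$ linearly from the point of the convex region where $h'=s$. The differentials agree by the maximum principle. This identification respects products, and turns inclusions of subcomplexes into continuation maps.

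\subsubsection{Standard properties}
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} There are exact triangles $V_{s}\to V_{s'}\to V_{(s,s')}\xrightarrow{\partial}V_{s}$. An even class $e\in V_{T}$ acts by maps $V_{I}\to V_{I+T}$. The action is associative and commutes with the triangles \cite[\S10]{CO}.
\item\label{W2} The BV operator $\Delta$, the product, the bracket, and the homotopies giving the BV relations all respect the action filtration. See \cite{Abo} for the relations, and \cite{AGV} for the filtered structure, which in the exact case is defined over $\Z$. Hence, for even classes $e_{1},e_{2}$ and $v\in V_{I}$:
\begin{equation*}
\begin{aligned}
\Delta(e_{1}v)&=\Delta(e_{1})v+e_{1}\Delta v+\{e_{1},v\},\\
\{e_{1}e_{2},v\}&=e_{1}\{e_{2},v\}+e_{2}\{e_{1},v\}.
\end{aligned}
\end{equation*}
\item\label{W3} Suppose $0\notin I$. If $I$ contains only periods of bad orbits, then $V_{I}=0$, because $p$ is odd. If $I$ contains the period of just one orbit $\gamma=x_{w}^{k}$, and $\gamma$ is good, then $V_{I}$ has a basis $\check\gamma,\hat\gamma$ with:
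\begin{equation*}
\abs{\check\gamma}=\mu(\gamma)-n,\qquad\abs{\hat\gamma}=\mu(\gamma)+1-n,\qquad\Delta\check\gamma=\pm k\hat\gamma.
\end{equation*}
See \cite{CFHW,BO,Gut}. This is a local computation at a Morse--Bott circle, which loop rotation covers $\abs{k}$ times, and it does not depend on the sign of $k$.
\end{enumerate}

\subsection{The barcode of a pseudo-rotation}\label{sec:barcode}

\begin{theorem}[{\c{C}ineli--Ginzburg--G\"urel \cite[\S1.2]{CGG24}}]\label{thm:cgg}
For a pseudo-rotation:
\begin{enumerate}[label=(\roman*)]
\item $\dim V_{s}=1$ for all $s>0$ outside $\Spec$, over any field.
\item Distinct closed orbits of positive period have distinct periods.
\item If $\gamma_{1},\gamma_{2},\dots$ are the good orbits of positive period, listed in order of their periods $c_{1}<c_{2}<\cdots$, then $\mu(\gamma_{j})=n-1+2j$.
\item Exactly $n$ of the prime orbits are non-alternating.
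\end{enumerate}
\end{theorem}

Part (ii) is their statement about homologically visible orbits, applied over $\F_{2}$, where every non-degenerate orbit is visible.

Thus $\abs{\check\gamma_{j}}=2j-1$ and $\abs{\hat\gamma_{j}}=2j$. Let $(s,s')$ be a short window about $c_{j}$. Since $V_{s}$ and $V_{s'}$ both have dimension one, \ref{W1} and induction on $j$ give:
\begin{equation}\label{eq:stair}
V_{s'}\text{ maps isomorphically onto }\F_{p}\hat\gamma_{j},\quad\text{and}\quad\partial\check\gamma_{j}\text{ spans }V_{s}.
\end{equation}
In particular, $V_{s}$ has degree $2j$ for $c_{j}<s<c_{j+1}$.

\subsection{Proof of Theorem \ref{thm:rigid}}\label{sec:proof-rigid}

\subsubsection{Orbits near a return time}\label{sec:matching}
Choose $\eta>0$ so that distinct points of $\Spec\cap[0,2a_{\max}]$ are more than $2\eta$ apart, and put $\delta_{0}=\eta/2p$. Fix $\delta<\delta_{0}$ and a $\delta$-return time $T$, with its even integers $K_{w}$. Note that $T>2a_{\max}$.

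For $1\le i\le p$, the orbit $x_{w}^{k-iK_{w}}$ has period:
\begin{equation}\label{eq:shift}
ka_{w}-iT+\vartheta,\qquad\text{where }0<\vartheta<i\delta<\eta/2.
\end{equation}
Consider an interval in $(0,a_{\max}+\eta]$ whose endpoints are at distance at least $\eta$ from $\Spec$. By \eqref{eq:shift}, the assignment $x_{w}^{k}\mapsto x_{w}^{k-iK_{w}}$ is a bijection from the orbits with period in this interval to those with period in its translate by $-iT$. It preserves goodness, since $K_{w}$ is even. Also $iT$ and $\epsilon-iT$ lie outside $\Spec$ for $\epsilon\in[p\delta,2p\delta]$.

Let $J$ be the number of good orbits with period in $(0,T)$. Each $x_{w}$ contributes $K_{w}$ to $J$, or $K_{w}/2$ if it is alternating. Among the non-alternating prime orbits, let $x$ be the one for which $K_{w}a_{w}$ is largest. Write $a$ and $K$ for its period and its integer, and define $j_{0}$ by $x=\gamma_{j_{0}}$. Then $x^{K}=\gamma_{J}$.

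Let $e$ be a generator of $V_{T}$. It has degree $2J=\abs{\hat x^{K}}$.

\begin{lemma}\label{lem:degree}
For $0\le i\le p$ one has $\abs{\hat x^{1-iK}}=2j_{0}-2iJ$.
\end{lemma}

\begin{proof}
The case $i=0$ is the definition of $j_{0}$. For $i\ge1$, write $x^{iK-1}=\gamma_{j}$. There are $iJ$ good orbits of the form $x_{w}^{iK_{w}-l}$ with $0\le l<iK_{w}$, and every good orbit of positive period at most $(iK-1)a$ is among them. By the choice of $\eta$, such an orbit is longer than $x^{iK-1}$ exactly when $la_{w}<a$.

The good orbits with $l=0$ come from the non-alternating $x_{w}$, so there are $n$ of them. Those with $0<la_{w}<a$ correspond to $\gamma_{1},\dots,\gamma_{j_{0}-1}$. Hence $j=iJ-n-j_{0}+1$, and:
\begin{equation*}
\mu(x^{1-iK})=-(n-1+2j)=n-1+2j_{0}-2iJ.\qedhere
\end{equation*}
\end{proof}

\subsubsection{A local product}
The next lemma rests on the regularity of curves of zero energy and zero index. That idea appears in \cite{Sei}, and was applied to Hamiltonian pseudo-rotations in \cite{CGG20}.

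\begin{lemma}\label{lem:local}
Let $1\le i\le p$, $k=1-iK$, and $I=(a-\eta,a+\eta)-iT$. Then $e:V_{I}\to V_{I+T}$ sends $\hat x^{k}$ to a non-zero multiple of $\hat x^{k+K}$.
\end{lemma}

\begin{proof}
By \S\ref{sec:matching}, the only orbits in the two windows are $x^{k}$ and $x^{k+K}$.

Choose $H_{1}=h_{1}(r)$ and $H_{2}=h_{2}(r)$ as in \S\ref{sec:windows}, with the same intervals of concavity and convexity, such that $h_{1}'(1)=Ka$ and $h_{2}'(1)=ka$. Take them far enough along the direct system that $H_{1}$, $H_{2}$ and $H_{1}+H_{2}$ compute the groups involved. The three time-one maps fix the circle $x\subset\{r=1\}$ pointwise, and it represents $x^{K}$, $x^{k}$ and $x^{k+K}$ respectively.

Let $g$ be a small function supported near this circle, whose restriction to the circle has two critical points, both non-degenerate. Arrange that $dg=0$ at these points. Let $\psi_{l}$ be the time-one map of $H_{l}$ composed with that of $g$, for $l=1,2$. Then $\psi_{1}\psi_{2}$ is a perturbation of the time-one map of $H_{1}+H_{2}$, generated to first order by $2g$ along the circle.

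By the usual Morse--Bott perturbation \cite{CFHW}, each of $\psi_{1}$, $\psi_{2}$ and $\psi_{1}\psi_{2}$ has exactly two fixed points near the circle, namely the two critical points, and they are non-degenerate. The same point $z$ is the generator of higher degree for all three maps. Perturb away from the circle to make the other fixed points non-degenerate.

Define the product using the flat connection over the pair of pants with holonomies $\psi_{1}$ and $\psi_{2}$. The energy of a solution is the sum of the input actions minus the output action. The three actions of $z$ add up exactly. So a solution with all three asymptotics at $z$ has zero energy, and is the constant section $z$.

This section is regular. An element $\xi$ of the kernel of the linearized operator is a decaying holomorphic section of a flat symplectic vector bundle. Its energy is the integral of $\frac12d(\omega(\xi,\nabla\xi))$, which vanishes. Hence $\xi$ is parallel, and therefore zero. The index is $\abs{\hat x^{K}}+\abs{\hat x^{k}}-\abs{\hat x^{k+K}}$, which is zero by Lemma \ref{lem:degree}. So the operator is invertible. By compactness, the coefficient of $z$ in $z\cdot z$ remains $\pm1$ after a small generic perturbation of the data.

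Finally, $x^{K}$ is the last good orbit below $T$. By \eqref{eq:stair}, $e$ is represented by a non-zero multiple of $z$ plus generators of strictly smaller action. For action reasons, the latter do not contribute to the coefficient of $z$ in $e\cdot z$. That coefficient is therefore non-zero.
\end{proof}

\subsubsection{Descending the barcode}
For $1\le j\le j_{0}$, put $I_{j}=(c_{j}-\eta,c_{j}+\eta)$.

\begin{lemma}\label{lem:frob}
The map $e^{p}:V_{I_{j}-pT}\to V_{I_{j}}$ commutes with $\Delta$.
\end{lemma}

\begin{proof}
The group $V_{pT}$ has no classes of odd degree, so $\Delta(e^{p})=0$. By \ref{W2}:
\begin{equation*}
\Delta(e^{p}v)-e^{p}\Delta v=\{e^{p},v\}=p\,e^{p-1}\{e,v\}=0.\qedhere
\end{equation*}
\end{proof}

Put $s_{0}=p\delta$ and $s_{j}=c_{j}+\eta$ for $j\ge1$.

\begin{lemma}\label{lem:descend}
Let $1\le j\le j_{0}$. If $\hat\gamma_{j}$ lies in the image of $e^{p}:V_{I_{j}-pT}\to V_{I_{j}}$, then $e^{p}:V_{s_{j-1}-pT}\to V_{s_{j-1}}$ is surjective.
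\end{lemma}

\begin{proof}
Write $\gamma_{j}=x_{w}^{k}$. Since $c_{j}\le a_{\max}$, we have $0<k<p$. The only orbit in $I_{j}-pT$ is the good orbit $\beta=x_{w}^{k-pK_{w}}$. Its multiplicity is prime to $p$, so $\Delta\check\beta$ is a non-zero multiple of $\hat\beta$.

The indices of $\beta$ and $\gamma_{j}$ have the same parity, and $e^{p}$ is even. So the hypothesis says that $e^{p}\hat\beta\ne0$. By Lemma \ref{lem:frob}:
\begin{equation*}
\Delta(e^{p}\check\beta)=e^{p}\Delta\check\beta\ne0.
\end{equation*}
Thus $e^{p}\check\beta$ is a non-zero multiple of $\check\gamma_{j}$. By \eqref{eq:stair}, the class $e^{p}\partial\check\beta=\partial(e^{p}\check\beta)$ spans $V_{c_{j}-\eta}$.

The interval $(s_{j-1},c_{j}-\eta)$ contains neither $0$ nor the period of a good orbit. The same is true of its translate by $-pT$, by \eqref{eq:shift}. The continuation maps across these two intervals are isomorphisms by \ref{W3}, and they commute with $e^{p}$. The claim follows.
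\end{proof}

We can now finish. Applying Lemma \ref{lem:local} for $i=p,p-1,\dots,1$ shows that the hypothesis of Lemma \ref{lem:descend} holds for $j=j_{0}$. If $j\ge2$, the conclusion of Lemma \ref{lem:descend} for $j$ implies its hypothesis for $j-1$. This is because $V_{s_{j-1}}\to V_{I_{j-1}}$ commutes with $e^{p}$, and has image $\F_{p}\hat\gamma_{j-1}$ by \eqref{eq:stair}.

Descending to $j=1$, we find $v\in V_{p\delta-pT}$ with $e^{p}v=1\in V_{p\delta}$. Let $e'$ be the image of $e^{p-1}v\in V_{p\delta-T}$ in $V_{\epsilon-T}$. Then $ee'=1$, and $e'e=1$ by commutativity. This proves Theorem \ref{thm:rigid}.\hfill$\square$

\subsection{Proofs of Theorems \ref{thm:closing} and \ref{thm:c0}}\label{sec:applications}

Unless stated otherwise, the constants $c,C>0$ in this subsection depend only on $\alpha$ and $p$. A \emph{density} is a smooth function $b:[0,1]\to[0,\infty)$ with integral $1$.

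\subsubsection{A Hamiltonian with vanishing Floer group}
The next lemma is an elementary and quantitative case of the computation of Floer groups of small contact Hamiltonians; compare \cite{CHK}.

\begin{lemma}\label{lem:vanish}
For $q\in Y$ and $0<\rho\le1$ there is a function $\kappa:Y\to[-1,1]$, non-negative outside $U_{\rho}(q)$, with the following property. If $0<\lambda\le c\rho^{2}$, $0<\epsilon\le c\lambda\rho^{2}$, and $b$ is a density, then $\epsilon+\lambda b(t)\kappa$ is admissible and its Floer group vanishes.
\end{lemma}

\begin{proof}
Fix a smooth positive radial function $N$ on $\C^{n}$ which equals $\abs{z}$ outside a compact set and satisfies $N\nabla N=\theta z$, where $0\le\theta\le1$. Let $u=q/\abs{q}$ and $\ell=\langle z,u\rangle$, and put:
\begin{equation*}
Q=N^{2}\cos\rho-N\ell.
\end{equation*}
Outside a compact set, $Q$ is homogeneous of degree two, and is negative exactly on the cone over $U_{\rho}(q)$. Its Hessian is bounded independently of $q$ and $\rho$. Its derivative in the direction $u$ satisfies:
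\begin{equation*}
\partial_{u}Q=\theta\,(2\ell\cos\rho-\ell^{2}/N)-N\le-N\sin^{2}\rho.
\end{equation*}
After multiplying $Q$ by a fixed positive constant, we have $Q=r\kappa$ outside a compact set, with $\abs{\kappa}\le1$. The Hamiltonian vector field $X_{Q}$ satisfies $\rho^{2}N/C\le\abs{X_{Q}}\le CN$.

Fix a smooth function $H_{0}$ equal to $r$ outside a compact set. Let $z(t)$ be a trajectory of $\epsilon H_{0}+\lambda b(t)Q$ starting at $z$, where $\epsilon\le\lambda\le1$. Both $X_{H_{0}}$ and $X_{Q}$ are uniformly Lipschitz. Gr\"onwall's inequality gives $\abs{z(t)-z}\le C\lambda N(z)$, and hence:
\begin{equation*}
\abs{z(1)-z-\lambda X_{Q}(z)}\le C(\epsilon+\lambda^{2})N(z).
\end{equation*}
For small $c$, the right side is less than $\lambda\abs{X_{Q}(z)}$. So the time-one map has no fixed point in $\C^{n}$. This gives admissibility, and the Floer complex is zero.
\end{proof}

\subsubsection{Forcing discriminant points}

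\begin{prop}\label{prop:force}
Let $0<\rho\le1$, $0<\lambda\le c\rho^{2}$ and $0<\delta\le c\lambda\rho^{2}$, and let $T$ be a $\delta$-return time. Let $h^{\sigma}$, $\sigma\in[0,1]$, be a smooth family of contact Hamiltonians, non-increasing in $\sigma$, with $h^{0}=T$. Suppose that, for some $q\in Y$ and some density $b$:
\begin{equation}\label{eq:dent}
h^{1}_{t}\circ R_{Tt}\le T-\lambda b(t)\quad\text{on }U_{2\rho}(q).
\end{equation}
Then some $h^{\sigma}$ is not admissible.
\end{prop}

\begin{proof}
Suppose they are all admissible, and let $\varphi_{t}$ be the isotopy generated by $h^{1}$. By \ref{H3}, choose $\epsilon\in[p\delta,2p\delta]$ so that $R_{(\epsilon-T)t}\varphi_{t}$ is admissible. By \eqref{eq:compose}, its Hamiltonian is:
\begin{equation*}
F_{t}=\epsilon-T+h^{1}_{t}\circ R_{(T-\epsilon)t}\le\epsilon.
\end{equation*}
Take $c$ small enough that Theorem \ref{thm:rigid} and Lemma \ref{lem:vanish} apply, that $\epsilon+\lambda<a_{\min}$, and that $R_{-\epsilon t}(U_{\rho}(q))\subset U_{2\rho}(q)$ for $t\in[0,1]$.

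By \ref{H1}, the map $\HF(h^{1})\to V_{T}$ is an isomorphism, so $e$ is the image of a class $e_{1}\in\HF(h^{1})$. By \ref{H2}, the class $e'e_{1}\in\HF(F)$ continues to $e'e=1\in V_{\epsilon}$. The map $V_{\epsilon}\to\HF(\epsilon+\lambda b)$ is an isomorphism, again by \ref{H1}. Therefore the continuation map:
\begin{equation*}
\HF(F)\to\HF(\epsilon+\lambda b)
\end{equation*}
is non-zero.

On the other hand, \eqref{eq:dent} gives $F_{t}\le\epsilon-\lambda b(t)$ on $U_{\rho}(q)$, and $F_{t}\le\epsilon$ holds everywhere. Hence:
\begin{equation*}
F\le\epsilon+\lambda b\kappa\le\epsilon+\lambda b.
\end{equation*}
So the map factors through $\HF(\epsilon+\lambda b\kappa)=0$, a contradiction.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:closing}}
Choose $q$, $\rho\le1$, $f_{0}>0$ and $0<t_{0}<a_{\min}$ so that $f\circ R_{t}\ge f_{0}$ on $U_{2\rho}(q)$ for all $t\in[0,t_{0}]$. Set:
\begin{equation*}
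\lambda=\tau_{0}f_{0}t_{0}/4,\qquad\delta=c\lambda\rho^{2},
\end{equation*}
with $\tau_{0}$ small enough that $\tau_{0}f_{0}\le1$ and $\lambda\le c\rho^{2}$. Choose a $\delta$-return time $T\le C\delta^{1-m}$. Then $T$ is at most $\tau_{0}^{1-m}$ times a constant depending on $\alpha$ and $f$.

The Hamiltonian $h^{\sigma}=T/(1+\sigma\tau_{0}f)$ generates the Reeb flow of $(1+\sigma\tau_{0}f)\alpha$, run at speed $T$. Choose a density $b\le2T/t_{0}$ supported in $[0,t_{0}/T]$. For $t$ in this interval, on $U_{2\rho}(q)$ we have:
\begin{equation*}
T-h^{1}\circ R_{Tt}\ge T\tau_{0}f_{0}/2\ge\lambda b(t).
\end{equation*}
For other $t$ the inequality \eqref{eq:dent} is trivial. By Proposition \ref{prop:force}, there is $\tau=\sigma\tau_{0}$ for which $(1+\tau f)\alpha$ has a $T$-periodic Reeb orbit.

Since $T\notin\Spec$, we have $\tau>0$. On $\{f=0\}$ we have $df=0$, so the Reeb fields of $\alpha$ and $(1+\tau f)\alpha$ agree there. An orbit contained in $\{f=0\}$ would thus be a $T$-periodic orbit of $\alpha$, and there is none. So the orbit meets $\{f>0\}$.\hfill$\square$

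\subsubsection{Proof of Theorem \ref{thm:c0}}
Let $\rho=(\delta/c^{2})^{1/4}$ and $\lambda=c\rho^{2}$, and suppose that $R_{T}$ displaces $U=U_{3\rho}(q)$. Choose $g\ge0$ with compact support in $U$ and $g\ge\lambda$ on $U_{2\rho}(q)$. Put:
\begin{equation*}
h^{\sigma}_{t}=T-\sigma g\circ R_{-Tt}.
\end{equation*}
Then \eqref{eq:dent} holds with $b=1$. By \eqref{eq:compose}, the time-one map of $h^{\sigma}$ is $R_{T}\psi$, where $\psi$ is supported in $U$. This map sends $U$ off itself, and outside $U$ it agrees with $R_{T}$, which has no fixed points. So every $h^{\sigma}$ is admissible, contradicting Proposition \ref{prop:force}. This proves the first assertion.

Consequently, for each $y\in Y$ there is $y'$ such that $y'$ and $R_{T}(y')$ both lie within $C\delta^{1/4}$ of $y$. The Lipschitz constant of $R_{T}$ is at most $e^{LT}$, for some $L$ depending only on $\alpha$. Hence:
\begin{equation*}
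\sup_{y}\mathrm{dist}(R_{T}(y),y)\le C\delta^{1/4}(1+e^{LT}).
\end{equation*}
If $\delta<e^{-AT}$ and $A\to\infty$, the right side tends to zero. Moreover $T\to\infty$ as $\delta\to0$, since $a_{1}/a_{2}$ is irrational by Theorem \ref{thm:cgg}(ii). Two open sets at positive distance from each other then show that the flow is not topologically mixing.\hfill$\square$

\begin{thebibliography}{CFHW96}

\bibitem[Abo15]{Abo} M.~Abouzaid. Symplectic cohomology and Viterbo's theorem. In \emph{Free Loop Spaces in Geometry and Topology}, EMS, 2015.

\bibitem[AGV22]{AGV} M.~Abouzaid, Y.~Groman, and U.~Varolgunes. Framed $E_{2}$ structures in Floer theory. arXiv:2210.11027.

\bibitem[BO17]{BO} F.~Bourgeois and A.~Oancea. $S^{1}$-equivariant symplectic homology and linearized contact homology. \emph{Int. Math. Res. Not.}, 2017.

\bibitem[Bra15]{Bra} B.~Bramham. Pseudo-rotations with sufficiently Liouvillean rotation number are $C^{0}$-rigid. \emph{Invent. Math.}, 199, 2015.

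\bibitem[Can23]{Can23} D.~Cant. Shelukhin's Hofer distance and a symplectic cohomology barcode for contactomorphisms. arXiv preprint, 2023.

\bibitem[Can24]{Can24} D.~Cant. Remarks on eternal classes in symplectic cohomology. arXiv preprint, 2024.

\bibitem[CDPT24]{CDPT} J.~Chaidez, I.~Datta, R.~Prasad, and S.~Tanny. Contact homology and higher dimensional closing lemmas. \emph{J. Mod. Dyn.}, 20, 2024.

\bibitem[CFHW96]{CFHW} K.~Cieliebak, A.~Floer, H.~Hofer, and K.~Wysocki. Applications of symplectic homology II: stability of the action spectrum. \emph{Math. Z.}, 223, 1996.

\bibitem[CFO10]{CFO} K.~Cieliebak, U.~Frauenfelder, and A.~Oancea. Rabinowitz Floer homology and symplectic homology. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 43, 2010.

\bibitem[CGG20]{CGG20} E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel. Pseudo-rotations and holomorphic curves. \emph{Selecta Math.}, 26, 2020.

\bibitem[CGG24]{CGG24} E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel. Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

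\bibitem[CGG26a]{CGG26a} E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel. Filtered symplectic homology and closed Reeb orbits. arXiv:2606.13372.

\bibitem[CGG26b]{CGG26b} E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel. On the Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.

\bibitem[CHK23]{CHK} D.~Cant, J.~Hedicke, and E.~Kilgore. Extensible positive loops and vanishing of symplectic cohomology. arXiv:2311.18267.

\bibitem[CO18]{CO} K.~Cieliebak and A.~Oancea. Symplectic homology and the Eilenberg--Steenrod axioms. \emph{Algebr. Geom. Topol.}, 18, 2018.

\bibitem[CS24]{CS} E.~\c{C}ineli and S.~Seyfaddini. The strong closing lemma and Hamiltonian pseudo-rotations. \emph{J. Mod. Dyn.}, 20, 2024.

\bibitem[CT23]{CT} J.~Chaidez and S.~Tanny. Elementary SFT spectral gaps and the strong closing property. arXiv preprint, 2023.

\bibitem[DUZ23]{DUZ} D.~Djordjevi\'c, I.~Uljarevi\'c, and J.~Zhang. Quantitative characterization in contact Hamiltonian dynamics -- I. arXiv:2309.00527.

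\bibitem[GG18]{GG} V.~L. Ginzburg and B.~Z. G\"urel. Hamiltonian pseudo-rotations of projective spaces. \emph{Invent. Math.}, 214, 2018.

\bibitem[Gut17]{Gut} J.~Gutt. The positive equivariant symplectic homology as an invariant for some contact manifolds. \emph{J. Symplectic Geom.}, 15, 2017.

\bibitem[HWZ98]{HWZ} H.~Hofer, K.~Wysocki, and E.~Zehnder. The dynamics on three-dimensional strictly convex energy surfaces. \emph{Ann. of Math.}, 148, 1998.

\bibitem[Iri15]{Iri15} K.~Irie. Dense existence of periodic Reeb orbits and ECH spectral invariants. \emph{J. Mod. Dyn.}, 9, 2015.

\bibitem[Iri22]{Iri22} K.~Irie. Strong closing property of contact forms and action selecting functors. arXiv preprint, 2022.

\bibitem[JS24]{JS} D.~Joksimovi\'c and S.~Seyfaddini. A H\"older-type inequality for the $C^{0}$ distance and Anosov--Katok pseudo-rotations. \emph{Int. Math. Res. Not.}, 2024.

\bibitem[Kat73]{Kat} A.~Katok. Ergodic perturbations of degenerate integrable Hamiltonian systems. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 37, 1973.

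\bibitem[MU19]{MU} W.~J. Merry and I.~Uljarevi\'c. Maximum principles in symplectic homology. \emph{Israel J. Math.}, 229, 2019.

\bibitem[Sei15]{Sei} P.~Seidel. The equivariant pair-of-pants product in fixed point Floer cohomology. \emph{Geom. Funct. Anal.}, 25, 2015.

\bibitem[UZ22]{UZ} I.~Uljarevi\'c and J.~Zhang. Hamiltonian perturbations in contact Floer homology. arXiv:2203.12300.

\end{thebibliography}
\end{document}
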